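\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Unconditional Comparison of Zeros]{An Unconditional Comparison of the Zeros of Two Automorphic $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bombieri and Perelli proved that two different $L$-functions of the same degree differ in a positive proportion of their zeros, provided both satisfy a zero-density estimate of Selberg's type. That estimate is unknown for general $L$-functions of degree three or more. We prove their conclusion with no hypothesis on the zeros, for cuspidal automorphic $L$-functions over $\mathbb Q$ of every degree, with an explicit constant and in intervals of length $T^\theta$. We also allow the degrees to differ by one. In fact, a nontrivial quotient of products of such $L$-functions which has degree at most one is either a shifted Dirichlet $L$-function or has $\gg T\log T$ poles up to height $T$.
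\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_d$ over $\mathbb Q$, and let $m_\pi(\rho)$ be the multiplicity of $\rho=\beta+i\gamma$ as a nontrivial zero of $L(s,\pi)$. There are asymptotically $d\frac{T}{2\pi}\log T$ such zeros with $0<\gamma\le T$. If $\pi'\not\cong\pi$ is a second representation, of $\mathrm{GL}_{d'}$, one expects the two $L$-functions to have essentially no zeros in common. This is measured by
\[
D(T;\pi,\pi'):=\sum_{0<\gamma\le T}\max\{m_{\pi'}(\rho)-m_\pi(\rho),\,0\},
\]
the sum being over distinct points. Thus $D$ counts the poles of $L(s,\pi)/L(s,\pi')$ which come from nontrivial zeros. Our main result gives its order of magnitude.

\begin{theorem}\label{thm1}
Suppose that $\pi\not\cong\pi'$ and $d\le d'+1$. Then $D(T;\pi,\pi')\gg_{\pi,\pi'}T\log T$ for all large $T$. If $d=d'$, then
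\[
D(T;\pi,\pi')\ge\left(\frac5{48}+o(1)\right)\frac{T}{2\pi}\log T.
\]
\end{theorem}

For example, one may take $\pi'$ to be the contragredient of a representation which is not self-dual, or $\pi'=\pi\otimes|\det|^{iy}$ with $y\ne0$ real.

We deduce Theorem \ref{thm1} from two statements about general quotients. Let $\pi_1,\dots,\pi_h$, with $h\ge1$, be pairwise non-isomorphic unitary cuspidal representations of $\mathrm{GL}_{d_1},\dots,\mathrm{GL}_{d_h}$ over $\mathbb Q$. For nonzero integers $e_j$ put
\begin{equation}\label{Fdef}
F(s):=\prod_{j\le h}L(s,\pi_j)^{e_j},\qquad \delta:=\sum_{j\le h} e_jd_j,\qquad \kappa:=\sum_{j\le h} e_j^2 .
\end{equation}
We call $\delta$ the degree of $F$. Let $P_F(T)$ be the number of poles of $F$ with $0\le\beta\le1$ and $0<\gamma\le T$, counted with multiplicity.

\begin{theorem}\label{thm2}
Suppose that $\delta=0$. Fix $0<\theta\le1$ and let $T^\theta\le H\le T$. As $T\to\infty$, the number of distinct points with $T<\gamma\le T+H$ at which $F$ has a zero or a pole is at least $(\frac5{24}+o(1))\frac{H}{2\pi}\log H$. Moreover,
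\[
P_F(T+H)-P_F(T)\ge\left(\frac5{48}+o(1)\right)\frac H{2\pi}\log H.
\]
\end{theorem}

\begin{theorem}\label{thm3}
Suppose that $\delta\le1$. Then either $F(s)=L(s+iy,\chi)$ for a primitive Dirichlet character $\chi$ and a real $y$, or
\[
P_F(2T)-P_F(T)\gg_F T\log T\qquad\text{for all large }T.
\]
\end{theorem}

\begin{remark}
Theorems \ref{thm2} and \ref{thm3} also hold, with the same proofs, for the Artin $L$-function of a nonzero virtual character $\psi$ of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. In that case $\delta=\psi(1)$ and $\kappa=\langle\psi,\psi\rangle$. Thus the Dedekind zeta-functions of two fields of the same degree either coincide or differ in a positive proportion of their zeros.
\end{remark}

For two Dirichlet $L$-functions a positive proportion was obtained by Fujii \cite{Fuj74}. Murty and Murty \cite{MM94} showed that the zeros of two different members of the Selberg class differ in $\Omega(T)$ places. Bombieri and Perelli \cite{BP98} gained the missing logarithm for $L$-functions of equal degree with orthogonal coefficients, under the assumption
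\begin{equation}\label{density}
N(\sigma,T)\ll T^{1-c(\sigma-1/2)}\log T\qquad(\sigma\ge1/2)
\end{equation}
on the number of zeros with $\beta\ge\sigma$ and $0<\gamma\le T$. This is known in degree one, and for modular forms by work of Luo \cite{Luo95}, but not for general cusp forms of higher degree. When the numerator has the larger degree, counting zeros does not prevent the quotient from being entire. For $d=d'+1$, Booker \cite{Boo15} proved that it has infinitely many poles, by extending the classification of $L$-functions of degree at most one in \cite{KP99}. Theorem \ref{thm3} is a stable form of that classification for the functions \eqref{Fdef}: allowing $o(T\log T)$ poles produces no new examples.

Our starting point is the paper of Baluyot, Goldston, Suriajaya and Turnage-Butterbaugh \cite{BGST}. They showed that Montgomery's pair correlation theorem \cite{Mon73} needs no Riemann Hypothesis if each zero is kept at its complex position, though their application still required a hypothesis on the real parts. Alp\"oge and Furman \cite{AF26} removed it by studying the rank and signature of a truncation of Weil's form; see also \cite{Lam26}. We borrow from them the idea of counting zeros by a rank. Unlike the signature, the rank takes no notice of how far a zero lies from the critical line, and this lets us dispense with \eqref{density}. For Theorem \ref{thm2} we combine it with diagonal moment calculations of the kind made by Montgomery and by Rudnick and Sarnak \cite{RS96}.

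Theorem \ref{thm3} needs a further argument, since the zeros of $F$ would swamp the rank attached to $F'/F$. We work with $F$ itself and use Kronecker's observation that a Hankel operator built from residues has rank at most the number of poles. If the poles are few, the terms of length $T^x$ in the Dirichlet series of $F$ must usually have the same size as those of length $T^{1-x}$. Their mean squares, however, are in the ratio $x^{\kappa-1}:(1-x)^{\kappa-1}$.

The results have two limitations. They compare multiplicities, so they do not show that the two sets of zeros differ. They also stop at $\delta=1$, since for $\delta\ge2$ the argument would need mean values of Dirichlet polynomials longer than $T$. A proof of the Riemann Hypothesis has recently been announced by Alp\"oge (see the introduction of \cite{Xu26}); nothing below depends on it.

\section{Properties of the Quotient}

Implied constants may depend on $F$ and $\theta$. For $\sigma=\mathrm{Re}(s)\ge2$ write
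\[
F(s)=\sum_{n\ge1}\frac{f_n}{n^s}=\prod_pF_p(s),\qquad F_p(s)=\exp\Big(\sum_{k\ge1}\frac{a(p^k)}{kp^{ks}}\Big).
\]
The following lemma contains everything that we use about $F$.

\begin{lem}\label{lem1}
The function $F$ is meromorphic in the plane and has the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item There is a $\vartheta>0$ such that $a(n)\ll n^{1/2-\vartheta}$ for all prime powers $n$.
\item We have
\[
\sum_p\sum_{k\ge2}\frac{|a(p^k)|^2\log^2p}{p^k}<\infty\qquad\text{and}\qquad\sum_{p\le x}\frac{|a(p)|^2\log p}{p}\sim\kappa\log x.
\]
\item We have $F(s)=X(s)\overline{F(1-\overline s)}$, where $|X(1/2+it)|=1$. In any fixed vertical strip and for large $|t|$, the function $X$ is holomorphic and
\[
|X(\sigma+it)|\asymp|t|^{\delta(1/2-\sigma)},\qquad \frac{X'}{X}(\sigma+it)=-\delta\log|t|+O(1).
\]
\item For large $U$ there is a $t\in(U,U+1)$ such that $\frac{F'}{F}(\sigma+it)$ and $\log|F(\sigma+it)|$ are $O(\log^2U)$ for $-1\le\sigma\le2$.
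\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem1}]
Part (a) follows from the standard bound towards the Ramanujan conjecture \cite{LRS99,MS04}.

For the first claim in (b), the terms with $k\ge2/\vartheta$ converge by (a). For each fixed $k\ge2$ and each cuspidal $\pi$, the series $\sum_p|a_\pi(p^k)|^2(\log p)^2p^{-k}$ converges, where $a_\pi$ denotes the coefficients $a$ attached to $L(s,\pi)$. This is Hypothesis H of \cite{RS96}, proved in general by Jiang \cite{Jia25}. (It is immediate under the Ramanujan conjecture, and was known earlier for $d\le4$ \cite{RS96,Kim06}.)

Let $S$ be the set of ramified primes. The partial Rankin--Selberg function $L^S(s,\pi_i\times\widetilde\pi_j)$ has an absolutely convergent Euler product for $\sigma>1$. At $s=1$ it has a simple pole if $i=j$, and is holomorphic and nonzero otherwise \cite{JS81,Sha81}. Taking logarithmic derivatives and summing with weights $e_ie_j$ gives
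\[
\sum_{p\notin S}\sum_{k\ge1}\frac{|a(p^k)|^2\log p}{p^{k\sigma}}=\frac{\kappa}{\sigma-1}+O(1)\qquad(\sigma\to1^+).
\]
The terms with $k\ge2$ contribute $O(1)$, and Karamata's Tauberian theorem completes the proof of (b).

Part (c) is the functional equation together with Stirling's formula. For (d), choose $t$ at distance $\gg1/\log U$ from the ordinates of the zeros of every $L(s,\pi_j)$. The partial fraction expansion \cite[Proposition 5.7]{IK04} and (c) bound $F'/F$, and integration from $\sigma=2$ bounds $\log|F|$.
\end{proof}

For Artin $L$-functions the $a(n)$ are bounded, (b) follows from Chebotarev's theorem, and (c) and (d) follow from Brauer's theorem. This justifies the remark after Theorem \ref{thm3}.

\section{Sums over Poles}

Let $T^\theta\le H\le T$, and put $\LL=\log T$ and $\Delta=H/\LL^3$. We call a quantity \emph{negligible} if it is $O_A(T^{-A})$ for every $A$. Our weight is the entire function
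\[
w(t):=\frac1{\Delta\sqrt\pi}\int_{T+H/\LL}^{T+H-H/\LL}e^{-(t-y)^2/\Delta^2}\,dy.
\]
On the real line $0\le w\le1$, and $\int w^j\sim H$ for each fixed $j\ge1$. In a fixed horizontal strip $w$ is bounded. When $\mathrm{Re}(t)\notin(T+1,T+H-1)$ it is $O(e^{-\LL^4/2})$ there, with Gaussian decay at infinity. We write
\[
\check\phi(u):=\frac1{2\pi}\int_{-\infty}^\infty\phi(t)e^{iut}\,dt,\qquad\text{so that}\qquad \check w(u)\ll He^{-\Delta^2u^2/4}.
\]

Choose $T_1\in(T,T+1)$ and $T_2\in(T+H-1,T+H)$ by Lemma \ref{lem1}(d), and let $\mathcal R$ be the rectangle $-1\le\sigma\le2$, $T_1\le t\le T_2$. All zeros and poles of $F$ in $\mathcal R$ lie in the critical strip. The argument principle and Lemma \ref{lem1} give, with multiplicities,
\begin{equation}\label{count}
\#\{\text{zeros of $F$ in }\mathcal R\}-\#\{\text{poles of $F$ in }\mathcal R\}=\delta\frac{H}{2\pi}\LL+O(H).
\end{equation}

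For a meromorphic function $Q$ with no pole on $\partial\mathcal R$, define
\[
k_Q(u):=\frac1{2\pi i}\int_{\partial\mathcal R}Q(s)\,w\Big(\frac{s-1/2}{i}\Big)e^{u(s-1/2)}\,ds.
\]
Given $\ell>0$ and a bounded interval $I$, let $K_Q:L^2[0,\ell]\to L^2(I)$ be the integral operator with kernel $k_Q(u-v)$, where $u\in I$ and $v\in[0,\ell]$. A pole $\rho$ of order $r$ contributes $e^{(u-v)(\rho-1/2)}$ times a polynomial in $u-v$ of degree less than $r$. Hence
\begin{equation}\label{rank}
\rank K_Q\le\#\{\text{poles of $Q$ in $\mathcal R$, with multiplicity}\}.
\end{equation}

For $\phi\in L^2(\mathbb R)$, let $\TT[\phi]$ be the operator between the same spaces with kernel $\check\phi(u-v)$. We write $\|K\|_p$ for the $\ell^p$ norm of the singular values of an operator $K$. Plancherel's theorem gives
\begin{equation}\label{norms}
\|\TT[\phi]\|_\infty\le\sup|\phi|,\qquad\|\TT[\phi]\|_2^2\le\frac{\ell}{2\pi}\int_{-\infty}^\infty|\phi(t)|^2\,dt.
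\end{equation}

Finally, for a Dirichlet series $A(s)=\sum a_nn^{-s}$ and a fixed $W\in C_c^\infty(0,1)$, put
\[
A_W(s):=\sum_na_nW\Big(\frac{\log n}{\LL}\Big)n^{-s},\qquad W^*(x):=W(1-x).
\]

\begin{lem}\label{lem2}
In each of the following cases, $k_Q(u)-(\Phi w)^\vee(u)$ is negligible, uniformly in $u$.
\begin{enumerate}[label={\rm(\roman*)}]
\item Let $0<\epsilon<1/4$ be fixed, $Q=F'/F$, $|u|\le(\frac12-2\epsilon)\log H$, and
\[
\Phi(t)=-\frac{X'}{X}(\tfrac12+it)-2\,\mathrm{Re}\sum_{n\le H^{1/2-\epsilon}}\frac{\Lambda(n)a(n)}{n^{1/2+it}}.
\]
\item Let $\delta=1$ and $H=T$, and let $\tau>0$ be fixed. Let $Q=FM$, where $M(s)=\sum_{m\le T^{\tau/2}}c_mm^{-s}$ and $c_m\ll m^2$. Suppose that $W$ is real and equals $1$ on $[u/\LL-\tau,u/\LL+\tau]$, and let
\[
\Phi(t)=M(s)\Big(F_W(s)-X(s)\overline{F_{W^*}(s)}\Big),\qquad s=\tfrac12+it.
\]
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem2}]
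The horizontal sides of $\mathcal R$ are negligible, by Lemma \ref{lem1}(d) and the decay of $w$.

Consider (ii). On the right side of $\mathcal R$ we expand $F(s)=\sum f_nn^{-s}$, and on the left side we expand $F(s)=X(s)\sum\overline{f_n}n^{s-1}$. Each resulting term is holomorphic for $T_1\le t\le T_2$ in any fixed vertical strip. The term indexed by $m,n$ has size
\[
\ll\frac{|c_mf_n|}{\sqrt{mn}}\,w(t)\,e^{\lambda(\sigma-1/2)},\qquad
\lambda=\begin{cases}u-\log n-\log m&\text{on the right,}\\ u+\log n-\log m-\LL&\text{on the left.}\end{cases}
\]
We retain this term with weight $W(\log n/\LL)$ on the right and $W^*(\log n/\LL)$ on the left. Whenever the complementary weight is nonzero, we have $|\lambda|\ge\tau\LL/2$.

Move each complementary part to $\sigma=\frac12-C\,\mathrm{sgn}\,\lambda$, where $C$ is a large constant. The exponential decreases along the way, so the horizontal segments are negligible in total. Since $|\lambda|\ge\log n-O(\LL)$, on the new line we have
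\[
e^{-C|\lambda|}\le n^{-3}\,T^{O(1)-(C-3)\tau/2}.
\]
As $C$ is arbitrary, the complementary parts are negligible. The retained terms are finite in number. We move them to $\sigma=1/2$ and extend the integral to the whole line, which gives (ii).

For (i), on the left side we use
\[
\frac{F'}{F}(s)=\frac{X'}{X}(s)+\sum_n\Lambda(n)\overline{a(n)}\,n^{s-1}.
\]
Terms with $n>H^{1/2-\epsilon}$ have $\log n-|u|\ge\epsilon\log H$, and are removed by moving each side outwards as above. The remaining terms are moved to $\sigma=1/2$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

In this section $\delta=0$, $\ell=(\frac12-2\epsilon)\log H$, $I=[0,\ell]$ and $K=K_{F'/F}$. The first formula in the next lemma is an integrated version of the unconditional Montgomery theorem, for zeros and poles counted with opposite signs.

\begin{lem}\label{lem3}
As $T\to\infty$, we have
\[
\|K\|_2^2\sim\frac13\,\kappa\ell^3\frac{H}{2\pi}\qquad\text{and}\qquad\|K\|_4^4\sim\frac4{15}\,\kappa^2\ell^5\frac H{2\pi}.
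\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem3}]
Let $j=2$ or $4$, and put $N=H^{1/2-\epsilon}$. Since $X'/X$ is bounded on the critical line, \eqref{norms} shows that its contribution to $K$ has $\|\cdot\|_j^j\ll H\ell$. By Lemma \ref{lem2}(i) and the triangle inequality, we may replace $K$ by the self-adjoint operator $K_0$ with kernel
\[
\sum_rb_r\,\check w(u-v-\log r).
\]
Here $r$ runs over the prime powers $n\le N$ and their reciprocals, $b_n=-\Lambda(n)a(n)/\sqrt n$, and $b_{1/n}=\overline{b_n}$. With $u_{j+1}=u_1$, we have
\begin{equation}\label{trace}
\tr K_0^j=\sum_{r_1,\dots,r_j}b_{r_1}\cdots b_{r_j}\int_{[0,\ell]^j}\prod_{i\le j}\check w(u_i-u_{i+1}-\log r_i)\,du_1\cdots du_j.
\end{equation}

The arguments of $\check w$ add up to $-\log(r_1\cdots r_j)$. Either the numerator or the denominator of $r_1\cdots r_j$ is at most $N^2$. So if this product is not $1$, one of the arguments is $\gg H^{-1+2\epsilon}$ in absolute value, and the term is negligible.

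If the product is $1$, take $u_1$ and the first $j-1$ arguments $y_i$ as new variables. Let $\omega$ be the diameter of the set of partial sums of $\log r_1,\dots,\log r_j$. The integration over $u_1$ gives $(\ell-\omega)_++O(\sum|y_i|)$. The $j$-fold convolution of $\check w$ takes the value $\frac1{2\pi}\int w^j$ at $0$. Hence the integral in \eqref{trace} equals
\[
\frac{(\ell-\omega)_+}{2\pi}\int_{-\infty}^\infty w(t)^j\,dt+O(\LL^{3j}).
\]

By Lemma \ref{lem1}(b), the measure which places mass $|b_r|^2/\ell^2$ at $(\log r)/\ell$ converges weakly to $\kappa|x|\,dx$ on $[-1,1]$. Since $\int_{-1}^1|x|(1-|x|)\,dx=1/3$, this settles the case $j=2$.

If $r_1r_2r_3r_4=1$, then either the $r_i$ form two reciprocal pairs, or they are all powers of one prime. By H\"older's inequality and Lemma \ref{lem1}(a) and (b), the quadruples of the second kind have total weight
\[
\ll\sum_p\Big(\sum_k|b_{p^k}|\Big)^4\ll\sum_{p,k}k^6|b_{p^k}|^4\ll\sum_n|b_n|^2n^{-\vartheta}\ll1 .
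\]
These include every quadruple that can be paired in more than one way. It remains to add the contributions of the three pairings, which we measure in units of $\kappa^2\ell^5H/2\pi$. Each of the two pairings of cyclically adjacent indices contributes
\[
\int_0^1\Big(\int_0^1|u-v|\,dv\Big)^2du=\int_0^1\big(u^2-u+\tfrac12\big)^2du=\frac7{60}.
\]
The pairing $r_1r_3=r_2r_4=1$ contributes
\[
\iint|x||y|\,(1-|x|-|y|)_+\,dx\,dy=\frac1{30}.
\]
The total is $4/15$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Cauchy's inequality for the squares of the singular values gives
\[
\rank K\ge\frac{\|K\|_2^4}{\|K\|_4^4}=\Big(\frac5{12}+o(1)\Big)\frac{H\ell}{2\pi}.
\]
The poles of $F'/F$ are simple, and they are the distinct zeros and poles of $F$. The first assertion therefore follows from \eqref{rank} on letting $\epsilon\to0$. By \eqref{count}, the numbers of zeros and of poles in $\mathcal R$, with multiplicity, differ by $O(H)$. Their sum is at least $\rank K$, which gives the second assertion.
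\end{proof}

\section{Removing the Small Primes}

From now on $\delta=1$, $\kappa\ge2$ and $H=T$. For Dirichlet series $A=\sum a_nn^{-s}$ and $A'=\sum a'_nn^{-s}$ put
\[
\langle A,A'\rangle:=\sum_n\frac{a_n\overline{a'_n}}n,\qquad\|A\|^2:=\langle A,A\rangle=\mathbb E\Big|\sum_n\frac{a_nZ(n)}{\sqrt n}\Big|^2.
\]
Here $Z$ is completely multiplicative, and the $Z(p)$ are independent and uniformly distributed on the unit circle. If $A$ and $A'$ are polynomials of length at most $T^{1-c}$ with $c>0$ fixed, the decay of $\check w*\check w$ gives
\begin{equation}\label{mvt}
\frac1T\int_{-\infty}^\infty A(\tfrac12+it)\overline{A'(\tfrac12+it)}\,w(t)^2\,dt=\langle A,A'\rangle+o(\|A\|\|A'\|).
\end{equation}

Let $\eta>0$ be small and fixed, put $z=T^\eta$, and define
\[
F_0:=\prod_{p\le z}F_p,\qquad F_1:=\prod_{z<p\le T}F_p,\qquad G(s):=\prod_{z<p\le T}\Big(1+\frac{a(p)}{p^s}\Big)=\sum_n\frac{g_n}{n^s}.
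\]
Fix a smooth function $\varphi$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Writing $1/F_0(s)=\sum\mu_0(m)m^{-s}$, we take as mollifier
\[
M(s):=\sum_m\mu_0(m)\,\varphi\Big(\frac{\log m}{\log z}+\log\eta\Big)m^{-s}.
\]
Its length is at most $T^{\eta(1+\log(1/\eta))}$, and its coefficients are $O(m^2)$ by Lemma \ref{lem1}(a).

\begin{lem}\label{lem4}
For fixed $W\in C_c^\infty(0,1)$ we have
\[
\limsup_{T\to\infty}\|MF_W-G_W\|\ll_W\eta^{1-\kappa/2},
\]
with an implied constant independent of $\eta$. Also $\|G\|^2\to\eta^{-\kappa}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem4}]
Let $\alpha,\alpha'$ be complex numbers with real parts in $[-1,1]$, and put $v=|\alpha-\alpha'|$. We first show that, for large $z$ and some constant $C$,
\begin{equation}\label{ratio}
\Big\|\frac{F_0(s+\alpha/\log z)}{F_0(s+\alpha'/\log z)}-1\Big\|\ll v(1+v)^C.
\end{equation}
In the random model the factor of this ratio at $p$ is $e^{Y_p}$, where
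\[
Y_p=\sum_{k\ge1}\frac{a(p^k)}{kp^{k/2}}\big(p^{-k\alpha/\log z}-p^{-k\alpha'/\log z}\big)Z(p)^k.
\]
We have $Y_p\ll1$ by Lemma \ref{lem1}(a), and $\mathbb E\,e^{Y_p}=1$. Hence $\mathbb E|e^{Y_p}|^2=1+O(\mathbb E|Y_p|^2)$.

By Lemma \ref{lem1}(a) and (b), the terms with $k\ge2$ contribute $O(\min\{1,v^2\})$ to $\sum_{p\le z}\mathbb E|Y_p|^2$. By partial summation, the terms with $k=1$ contribute
\[
\ll\sum_{p\le z}\frac{|a(p)|^2}{p}\min\Big\{1,\frac{v\log p}{\log z}\Big\}^2\ll\log(1+v^2).
\]
By independence, the square of the left side of \eqref{ratio} is at most $(1+v^2)^{O(1)}-1$, which proves \eqref{ratio}.

The function $(1-\varphi(x))e^{-x}$ belongs to the Schwartz class. Thus $1-\varphi(x)=\int q(y)e^{(1+iy)x}\,dy$ with $q$ rapidly decreasing, and coefficient by coefficient
\[
M(s)=\frac1{F_0(s)}-\int_{-\infty}^\infty\frac{q(y)\,\eta^{1+iy}}{F_0\big(s-(1+iy)/\log z\big)}\,dy.
\]
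Applying \eqref{ratio} with $\alpha=i\eta\xi$, we obtain
\begin{equation}\label{moll}
\|M(s)F_0(s+i\xi/\LL)-1\|\ll\eta\,(1+|\xi|)^{C+1}\qquad(\xi\in\mathbb R).
\end{equation}

Now write $W(x)=\int\widetilde W(\xi)e^{-i\xi x}\,d\xi$. The coefficients of $F$ and $F_0F_1$ agree up to $T$, so
\[
M(s)F_W(s)-(F_1)_W(s)=\int_{-\infty}^\infty\widetilde W(\xi)\big(M(s)F_0(s+i\xi/\LL)-1\big)F_1(s+i\xi/\LL)\,d\xi.
\]
The two series in the integrand involve disjoint sets of primes, so the norm of their product is the product of their norms. By \eqref{moll}, the left side has norm $O_W(\eta\|F_1\|)$.

Finally, Lemma \ref{lem1}(a) and (b) give $\|G\|^2=\prod_{z<p\le T}(1+|a(p)|^2/p)\to\eta^{-\kappa}$. Expanding the exponential gives
\[
\|F_p\|^2=1+\frac{|a(p)|^2}p+O\Big(\frac{|a(p)|^2}{p^{1+2\vartheta}}+\sum_{k\ge2}\frac{|a(p^k)|^2}{p^k}\Big),
\]
and the sum of the error terms over $p>z$ tends to $0$. Since $G$ is the squarefree part of $F_1$, we have $\|F_1-G\|^2=\|F_1\|^2-\|G\|^2\to0$. The lemma follows.
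\end{proof}

\begin{lem}\label{lem5}
There is a constant $c_\kappa>0$ such that, for every $0<x<1$,
\[
\lim_{\eta\to0}\ \lim_{T\to\infty}\ \eta^\kappa\sum_{n\le T^x}\frac{|g_n|^2}n=c_\kappa x^\kappa.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem5}]
Let $\nu$ be the measure $\kappa\,dy/y$ on $(1,\infty)$, and put $R(y)=\sum_{r\ge0}\nu^{*r}([0,y])/r!$. The integers in the sum have at most $1/\eta$ prime factors, and $\max_{p>z}|a(p)|^2/p\to0$. By Lemma \ref{lem1}(b), the inner limit is therefore $\eta^\kappa R(x/\eta)$.

The identity $y\,\nu^{*r}=r\,(y\nu)*\nu^{*(r-1)}$ gives $yR'(y)=\kappa R(y-1)\le\kappa R(y)$ for $y>1$. Hence $R(y)/y^\kappa$ is nonincreasing and tends to a limit $c_\kappa\ge0$.

To see that $c_\kappa>0$, restrict $\nu$ to $(1,y]$. The resulting measure $\sum_r\nu^{*r}/r!$ has total mass $y^\kappa$ and mean less than $\kappa y$. Markov's inequality gives $R(2\kappa y)\ge y^\kappa/2$.
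\end{proof}

\section{A Test Polynomial}

A few poles far from the critical line could make a large contribution to a mean square. To rule this out we test against a polynomial whose third moment is bounded.

Let $0<\epsilon\le1/40$, and put $J=[\frac12+\epsilon,\frac12+2\epsilon]$. Choose a smooth $W$ with $0\le W\le1$ which equals $1$ within distance $2\epsilon^3$ of $J$ and vanishes beyond distance $3\epsilon^3$.

\begin{lem}\label{lem6}
Let $\epsilon$ be small enough in terms of $\kappa$, and $\eta$ small enough in terms of $\epsilon$, $W$ and $F$. Then for large $T$ there is a Dirichlet polynomial $B$ with the following properties, in which the implied constants are independent of $T$.
\begin{enumerate}[label={\rm(\alph*)}]
\item It is supported on integers with $\frac12+\epsilon+\epsilon^3\le\frac{\log n}{\LL}\le\frac12+2\epsilon-\epsilon^3$.
\item We have $\|B\|\ll1$ and $\int|B(\frac12+it)w(t)|^3\,dt\ll T$.
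\item We have $|\langle MF_W,B\rangle|-\|MF_{W^*}\|\,\|B\|\gg1$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem6}]
Choose a partition $\eta=x_0<x_1<\dots<x_k=\frac12-3\epsilon$ with mesh at most $\eta\epsilon^3$. Define
\[
S_i(s):=\sum_{T^{x_{i-1}}<p\le T^{x_i}}\frac{a(p)}{p^s},\qquad B:=\sum_{\mathbf r}\prod_{i\le k}\frac{S_i^{r_i}}{r_i!}.
\]
The sum is over the vectors $\mathbf r$ of nonnegative integers such that
\[
\sum_i r_ix_{i-1}\ge\tfrac12+\epsilon+\epsilon^3\qquad\text{and}\qquad\sum_i r_ix_i\le\tfrac12+2\epsilon-\epsilon^3.
\]
This is a finite set independent of $T$, and (a) is clear.

A product of a bounded number of the $S_i$ has bounded norm, so $\|B\|\ll1$. For the third moment it suffices to treat one term of $B$. Assign the size $x_i$ to a factor $S_i$. If some factor has size at least $1/8$, call it $D_1$. Otherwise collect factors into a product $D_1$ of total size between $1/8$ and $1/4$. Let $D_2$ be the product of the remaining factors.

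Both $D_1$ and $D_2$ have length at most $T^{1/2-3\epsilon}$, while $D_1D_2$ has length at most $T^{1/2+2\epsilon}$. Thus $D_1^2D_2$ and $D_1D_2^2$ have length at most $T^{1-\epsilon}$. By Cauchy's inequality and \eqref{mvt},
\[
\int|D_1D_2|^3w^3\le\Big(\int|D_1^2D_2|^2w^2\Big)^{1/2}\Big(\int|D_1D_2^2|^2w^2\Big)^{1/2}\ll T.
\]
This proves (b).

The terms of $B$ with a repeated prime factor have norm $o(1)$, because $\sum_{p>z}|a(p)|^4/p^2\to0$. The other terms form a subseries of $G$ on which $W(\log n/\LL)=1$. Therefore
\begin{equation}\label{proj}
\langle G_W,B\rangle=\|B\|^2+o(1).
\end{equation}
By the choice of mesh, this subseries includes every term of $G$ for which
\[
\tfrac12+\epsilon+2\epsilon^3\le\frac{\log n}{\LL}\le\tfrac12+2\epsilon-2\epsilon^3
\]
and $n$ has no prime factor above $T^{1/2-3\epsilon}$. The terms in this range which do have such a prime factor have squared norm at most
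\[
\sum_{T^{1/2-3\epsilon}<p\le T^{1/2+2\epsilon}}\frac{|a(p)|^2}p\sum_{m\le T^{5\epsilon}}\frac{|g_m|^2}{m}.
\]
For small $\eta$ and large $T$, Lemma \ref{lem1}(b) and Lemma \ref{lem5} show that this is $O_\kappa(\epsilon^{\kappa+1}\eta^{-\kappa})$. Since $\kappa\ge2$, Lemma \ref{lem5} now gives
\[
\eta^\kappa\|B\|^2\ge c_\kappa\int_J\kappa x^{\kappa-1}\,dx-O_\kappa(\epsilon^3),\qquad
\eta^\kappa\|G_{W^*}\|^2\le c_\kappa\int_J\kappa(1-x)^{\kappa-1}\,dx+O_\kappa(\epsilon^3).
\]

Again since $\kappa\ge2$, we have $x^{\kappa-1}-(1-x)^{\kappa-1}\gg_\kappa\epsilon$ on $J$. So the two integrals differ by $\gg_\kappa\epsilon^2$. Fixing $\epsilon$ small enough, we obtain
\[
\|B\|-\|G_{W^*}\|\ge c(\epsilon)\,\eta^{-\kappa/2},
\]
where $c(\epsilon)>0$ is independent of $\eta$. By \eqref{proj} and Lemma \ref{lem4}, applied to both $W$ and $W^*$, the expression in (c) is at least
\[
\|B\|\,\eta^{-\kappa/2}\big(c(\epsilon)-O_W(\eta)\big)+o(1).
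\]
This is $\gg1$ once $\eta$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm3}]
If $\delta<0$ the result follows from \eqref{count}, and if $\delta=0$ it follows from Theorem \ref{thm2}. If $\delta=\kappa=1$, then $F$ is the $L$-function of a single representation of $\mathrm{GL}_1$, which is the first alternative.

Suppose then that $\delta=1$ and $\kappa\ge2$. Take $\epsilon$, $W$, $\eta$ and $B$ as in Lemma \ref{lem6}, with $\eta$ so small that $M$ has length at most $T^{\epsilon^3/2}$. Implied constants may now depend on these choices. Put
\[
\ell=\epsilon^3\LL,\qquad I=\LL J+[0,\ell],\qquad K=K_{FM},\qquad P=P_F(2T)-P_F(T).
\]
Since $M$ is entire, \eqref{rank} gives $\rank K\le P$.

For $u\in I$ and $v\in[0,\ell]$, the point $(u-v)/\LL$ is within $\epsilon^3$ of $J$. So Lemma \ref{lem2}(ii) applies with $\tau=\epsilon^3$, and $\|K-\TT[\Phi w]\|_2$ is negligible. By \eqref{norms}, \eqref{mvt} and Lemma \ref{lem4},
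\begin{equation}\label{HS}
\|K\|_2^2\ll\ell T.
\end{equation}

Let $\Psi(t)=B(\frac12+it)w(t)$. By Lemma \ref{lem6}(a), the part of $\check\Psi$ outside $\LL J$ is negligible in $L^2$. For each $v\in[0,\ell]$ the interval $I-v$ contains $\LL J$. Plancherel's theorem therefore gives
\[
\tr\big(K\,\TT[\Psi]^*\big)=\frac\ell{2\pi}\int_{-\infty}^\infty\Phi(t)\overline{B(\tfrac12+it)}\,w(t)^2\,dt+o(1).
\]
We evaluate the contribution of the first term of $\Phi$ by \eqref{mvt}. The second term has modulus $|MF_{W^*}|$, and we bound its contribution by Cauchy's inequality and \eqref{mvt}. Lemma \ref{lem6}(c) then shows that
\begin{equation}\label{lower}
\big|\tr\big(K\,\TT[\Psi]^*\big)\big|\gg\ell T.
\end{equation}

For $V>0$ write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ is the restriction of $\Psi$ to the set on which $|\Psi|\le V$. By \eqref{norms} and Lemma \ref{lem6}(b),
\[
\|\TT[\Psi_1]\|_\infty\le V,\qquad\|\TT[\Psi_2]\|_2^2\ll\frac{\ell T}V.
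\]
Using $\|K\|_1\le P^{1/2}\|K\|_2$ and \eqref{HS}, we find that
\[
\big|\tr\big(K\,\TT[\Psi]^*\big)\big|\le\|K\|_1\|\TT[\Psi_1]\|_\infty+\|K\|_2\|\TT[\Psi_2]\|_2\ll V\sqrt{P\ell T}+\frac{\ell T}{\sqrt V},
\]
uniformly in $V$. We take $V$ to be a large constant and compare with \eqref{lower}. This gives $P\gg\ell T\gg T\log T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $F(s)=L(s,\pi)/L(s,\pi')$, so that $\delta=d-d'\le1$, $\kappa=2$, and $D(T;\pi,\pi')=P_F(T)+O(1)$. By Lemma \ref{lem1}(b), $\kappa$ is determined by $F$. It equals $1$ for a shifted Dirichlet $L$-function, so the first alternative of Theorem \ref{thm3} is excluded. This proves the first assertion. When $d=d'$, the second follows by applying Theorem \ref{thm2} to the intervals $(T/2^{j+1},T/2^j]$ and summing over $j$.
\end{proof}

\begin{thebibliography}{BGST24}

\bibitem[AF26]{AF26}
L.~Alp\"oge and R.~Furman.
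\newblock More than two thirds of the zeta zeros are simple and on the critical line.
\newblock arXiv:2608.13637, 2026.

\bibitem[BGST24]{BGST}
S.~A.~C. Baluyot, D.~A. Goldston, A.~I. Suriajaya, and C.~L. Turnage-Butterbaugh.
\newblock An unconditional Montgomery theorem for pair correlation of zeros of the Riemann zeta-function.
\newblock {\em Acta Arith.}, 214:357--376, 2024.

\bibitem[Boo15]{Boo15}
A.~R. Booker.
\newblock $L$-functions as distributions.
\newblock {\em Math. Ann.}, 363:423--454, 2015.

\bibitem[BP98]{BP98}
E.~Bombieri and A.~Perelli.
\newblock Distinct zeros of $L$-functions.
\newblock {\em Acta Arith.}, 83:271--281, 1998.

\bibitem[Fuj74]{Fuj74}
A.~Fujii.
\newblock On the zeros of Dirichlet $L$-functions. I.
\newblock {\em Trans. Amer. Math. Soc.}, 196:225--235, 1974.

\bibitem[IK04]{IK04}
H.~Iwaniec and E.~Kowalski.
\newblock {\em Analytic Number Theory}.
\newblock American Mathematical Society, Providence, RI, 2004.

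\bibitem[Jia25]{Jia25}
Y.~Jiang.
\newblock On Hypothesis H of Rudnick and Sarnak.
\newblock arXiv preprint, 2025.

\bibitem[JS81]{JS81}
H.~Jacquet and J.~A. Shalika.
\newblock On Euler products and the classification of automorphic representations I, II.
\newblock {\em Amer. J. Math.}, 103:499--558 and 777--815, 1981.

\bibitem[Kim06]{Kim06}
H.~H. Kim.
\newblock A note on Fourier coefficients of cusp forms on $\mathrm{GL}_n$.
\newblock {\em Forum Math.}, 18:115--119, 2006.

\bibitem[KP99]{KP99}
J.~Kaczorowski and A.~Perelli.
\newblock On the structure of the Selberg class, I: $0\le d\le1$.
\newblock {\em Acta Math.}, 182:207--241, 1999.

\bibitem[Lam26]{Lam26}
Y.~Lamzouri.
\newblock A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line.
\newblock arXiv:2609.02882, 2026.

\bibitem[LRS99]{LRS99}
W.~Luo, Z.~Rudnick, and P.~Sarnak.
\newblock On the generalized Ramanujan conjecture for $\mathrm{GL}(n)$.
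\newblock {\em Proc. Sympos. Pure Math.}, 66, part 2:301--310, 1999.

\bibitem[Luo95]{Luo95}
W.~Luo.
\newblock Zeros of Hecke $L$-functions associated with cusp forms.
\newblock {\em Acta Arith.}, 71:139--158, 1995.

\bibitem[MM94]{MM94}
M.~R. Murty and V.~K. Murty.
\newblock Strong multiplicity one for Selberg's class.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 319:315--320, 1994.

\bibitem[Mon73]{Mon73}
H.~L. Montgomery.
\newblock The pair correlation of zeros of the zeta function.
\newblock {\em Proc. Sympos. Pure Math.}, 24:181--193, 1973.

\bibitem[MS04]{MS04}
W.~M\"uller and B.~Speh.
\newblock Absolute convergence of the spectral side of the Arthur trace formula for $\mathrm{GL}_n$.
\newblock {\em Geom. Funct. Anal.}, 14:58--93, 2004.

\bibitem[RS96]{RS96}
Z.~Rudnick and P.~Sarnak.
\newblock Zeros of principal $L$-functions and random matrix theory.
\newblock {\em Duke Math. J.}, 81:269--322, 1996.

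\bibitem[Sha81]{Sha81}
F.~Shahidi.
\newblock On certain $L$-functions.
\newblock {\em Amer. J. Math.}, 103:297--355, 1981.

\bibitem[Xu26]{Xu26}
Y.~Xu.
\newblock Simple zeros of the Riemann zeta-function: a local multiplicity test and long mixed moments.
\newblock arXiv:2611.34546, 2026.

\end{thebibliography}

\end{document}
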